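\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\newtheorem{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\G}{\mathscr{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Pb}{\overline{P}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Spa}{\operatorname{Spa}}

\begin{document}

\title[A Fontaine--Wintenberger theorem]{A Fontaine--Wintenberger theorem for big Cohen-Macaulay algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

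\thanks{2020 {\em Mathematics Subject Classification\/}: 13A35, 13B22, 13D22, 13H10, 14G45}
\keywords{Absolute integral closure, big Cohen-Macaulay algebra, Fontaine ring, reduction to positive characteristic}

\begin{abstract}
Let $R$ be a complete Noetherian local domain of mixed characteristic, with dimension $d$ and perfect residue field $k$. We prove that the absolute integral closures of $R$ and of $k[[t_1,\ldots,t_d]]$ become tilts of one another after one passes to sequences and inverts those whose order tends to zero. This extends the Fontaine--Wintenberger theorem to every dimension, and it gives a two-way transfer principle, modulo $p$, between Noetherian rings of mixed and of positive characteristic. We also determine when the comparison holds without passing to sequences: exactly in the logarithmically \'etale case covered by Faltings' almost purity theorem.
\end{abstract}

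\maketitle
\tableofcontents

\section{Introduction}

An algebra $B$ over a Noetherian local ring $(R,\fm)$ is \emph{big Cohen-Macaulay} if $\fm B\ne B$ and some system of parameters of $R$ is a regular sequence on $B$. In equal characteristic, such algebras come from the following theorem \cite{HH92}. As usual, $R^+$ is the integral closure of a domain $R$ in an algebraic closure of its field of fractions.

\begin{theorem}[Hochster--Huneke]\label{HH}
If $S$ is an excellent local domain of characteristic $p>0$, then every system of parameters of $S$ is a regular sequence on $S^+$.
\end{theorem}

Rings containing $\mathbb{Q}$ are treated by reduction to characteristic $p$ (\cite{Ho75}, \cite{HH95}). In mixed characteristic, big Cohen-Macaulay algebras were constructed by Andr\'e (\cite{An1}, \cite{An2}). Shimomoto \cite{Sh18} proved that they can be taken to be integral perfectoid $R^+$-algebras, Andr\'e \cite{An3} and Gabber \cite{Ga18} made them weakly functorial, and Bhatt \cite{B20} proved that the $p$-adic completion of $R^+$ is one. These results run parallel to Theorem \ref{HH}, but they do not compare $R^+$ with its counterpart in positive characteristic.

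Shimomoto's construction suggests such a comparison. Let $R$ be a complete local domain of mixed characteristic $p$, with dimension $d$ and perfect residue field $k$. It is module-finite over the first of the two rings
$$
A:=W(k)[[x_2,\ldots,x_d]],\qquad S:=k[[t_1,\ldots,t_d]],
$$
so that $R^+=A^+$. Put $t:=t_1$. The Fontaine ring (or tilt) $(A^+)^\flat$ is an $S$-algebra via $t\mapsto p^\flat$ and $t_i\mapsto x_i^\flat$. In \cite{Sh18} it is mapped to an abstract perfect big Cohen-Macaulay algebra, supplied by Dietz's theory of seeds \cite{Di07}, which is then untilted. But $S$ has its own big Cohen-Macaulay algebra $S^+$, and $S^+$ is the absolute integral closure of every complete local domain of characteristic $p$ with dimension $d$ and residue field $k$. How are $(A^+)^\flat$ and $S^+$ related? For $d=1$, the first is the completion of the second, by the theorem of Fontaine and Wintenberger (see \cite[Theorem 3.7]{Sch12}). This article answers the question for all $d$.

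Extend the order valuations of the regular local rings $A$ and $S$ to real valuations of $A^+$ and $S^+$, both denoted by $v$. For $B=A^+$ or $B=S^+$, put
$$
\G(B):=\Sigma^{-1}\prod_{j\in\mathbb{N}}B,\qquad \Sigma:=\{(s_j)\mid v(s_j)\to0\}.
$$
This is a form of Gabber's device \cite{Ga18} for turning almost statements into exact ones.

\begin{maintheorem}\label{main1}
There is a ring isomorphism
$$
\G(A^+)/p\G(A^+)\cong\G(S^+)/t\G(S^+)
$$
which matches $p^{1/p^n},x_2^{1/p^n},\ldots,x_d^{1/p^n}$ with $t_1^{1/p^n},\ldots,t_d^{1/p^n}$ for every $n$. The $p$-adic completion $\G(A^+)^\wedge$ is integral perfectoid, its Fontaine ring is the $t$-adic completion $\G(S^+)^\wedge$, and
$$
\G(A^+)^\wedge\cong W\big(\G(S^+)^\wedge\big)/(p-[t]).
$$
\end{maintheorem}

The right hand side of the last formula is built from $k[[t_1,\ldots,t_d]]$ alone. It is big Cohen-Macaulay by Theorem \ref{HH}, and it receives a map from $R^+$. Thus the existence theorems of Andr\'e and Shimomoto follow from Theorem \ref{HH} by tilting (Corollary \ref{existence}).

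Main Theorem \ref{main1} has a consequence that does not mention $\G$. Let $B$ be $A^+/pA^+$ or $S^+/tS^+$. Both are algebras over $\Pb:=S^{1/p^\infty}/(t)$, and $\min(v,1)$ defines a function on $B$, again written $v$. For $u\in B$ and a finitely generated ideal $I\subset B$, the \emph{colon order} is
$$
\theta_B(u;I):=\inf\{v(c)\mid c\in B,\ cu\in I\}\in[0,1].
$$
In characteristic $p$, its vanishing is membership in the tight closure \cite{HH91}. In mixed characteristic, its vanishing is membership in a closure of the kind introduced by Heitmann \cite{He01}. The case $I=0$ measures how nearly the equation $u=0$ holds.

\begin{maintheorem}\label{main2}
For $1\le a\le m$, let $u_a\in\Pb[Y_1,\ldots,Y_r]$ be a homogeneous polynomial and let $I_a$ be an ideal generated by finitely many homogeneous polynomials. Then the closure in $[0,1]^m$ of the set
$$
\big\{\big(\theta_B(u_a(y);I_a(y))\big)_{1\le a\le m}\ \big|\ y\in B^r\big\}
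$$
is the same for $B=A^+/pA^+$ as for $B=S^+/tS^+$.
\end{maintheorem}

So a closed condition on colon orders holds for all finite extensions of $A$ modulo $p$ if and only if it holds for all finite extensions of $S$ modulo $t$. The prime $p$ is fixed here, and there is no bound on the complexity of the extensions. This distinguishes the result from the transfer theorems of Schoutens \cite{Sc03}, which require the residue characteristic or the ramification to be large in terms of the complexity.

Our last theorem shows that $\G$ cannot be omitted once $d\ge2$. Let
$$
H:=W\big((S^+)^\wedge\big)/(p-[t])
$$
be the untilt of $S^+$ itself. It is an integral perfectoid big Cohen-Macaulay $A$-algebra.

\begin{maintheorem}\label{main3}
Let $R$ be a normal domain that is a module-finite extension of $A$. There is an $A$-algebra map $R\to H$ if and only if $A\to R$ is \'etale after inverting $px_2\cdots x_d$. In particular, if $d\ge2$, there is no $\Pb$-algebra map $A^+/pA^+\to S^+/tS^+$.
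\end{maintheorem}

This ramification condition is the one under which the homological conjectures were deduced from almost purity before Andr\'e's work (\cite{B14}, \cite{Sh16}). Its sufficiency is a routine application of those methods. What is new is its necessity.

The proofs rest on the following tools.
\begin{enumerate}
\item[$\bullet$] Scholze's approximation lemma and his tilting equivalence for finite \'etale algebras \cite{Sch12}. They tilt a branched cover outside a thin neighborhood of its branch locus.
\item[$\bullet$] The computation behind Bhatt's quantitative Riemann extension theorem \cite[Theorem 4.2]{B18}. We apply it to approximations of the discriminant that vary with the neighborhood. As a result, we use neither Andr\'e's flatness lemma nor the perfectoid Abhyankar lemma.
\item[$\bullet$] An identity principle for $H$, in the spirit of Heitmann's theorem that the completion of $R^+$ is a domain \cite{He22}.
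\end{enumerate}
Ultraproducts of absolute integral closures were used in equal characteristic zero by Aschenbrenner and Schoutens \cite{AS07}, and ultrapowers of perfectoid fields were compared with their tilts by Jahnke and Kartas \cite{JK23}.

\section{Notation and conventions}\label{notation}

Rings are commutative with identity. We fix a prime $p$, a perfect field $k$ of characteristic $p$, and the rings $A$ and $S$ of the introduction. We put $x_1:=p$ and write $\ord$ for the order valuation of a regular local ring. The symbol $\wedge$ denotes $p$-adic completion in mixed characteristic and $t$-adic completion in characteristic $p$.

Choose compatible $p$-power roots of $x_1,\ldots,x_d$ in $A^+$. Put
$$
A_n:=A[x_1^{1/p^n},\ldots,x_d^{1/p^n}],\qquad A_\infty:=\bigcup_nA_n,\qquad P:=(S^{1/p^\infty})^\wedge .
$$
Sending $x_i^{1/p^n}$ to $t_i^{1/p^n}$ identifies $A_\infty/pA_\infty$ with $\Pb=P/tP$.

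The Fontaine ring of a ring $B$ is $B^\flat:=\varprojlim_{b\mapsto b^p}B/pB$. Thus $A_\infty^\flat=P$. An $A_\infty$-algebra $B$ is \emph{integral perfectoid} if it is nonzero, $p$-torsion free and $p$-adically complete, and the Frobenius map $B/p^{1/p}B\to B/pB$ is bijective. In that case
\begin{equation}\label{untilt}
B^\flat/tB^\flat\cong B/pB,\qquad B\cong W(B^\flat)/(p-[t]),
\end{equation}
and $a^\sharp\in B$ denotes the class of the Teichm\"uller lift $[a]$. Conversely, every nonzero, $t$-torsion free, $t$-adically complete perfect $P$-algebra is the Fontaine ring of the integral perfectoid algebra given by this formula (see \cite[\S3 and \S6]{Sh18}).

Let $C$ be the completion of the field of fractions of $A^+$ with respect to $v$. It is algebraically closed, and so is its tilt $C^\flat$. The map $A_\infty\to\cO_C$ tilts to $P\to\cO_{C^\flat}$. We claim that the latter induces $\ord$ on $S$. The regular parameters $x_i^{1/p^n}$ of $A_n$ all have value $p^{-n}$, and the residues of $(x_i/p)^{1/p^n}$ for $i\ge2$ are algebraically independent over $k$. Hence $v=p^{-n}\ord$ on $A_n$. The claim follows by applying this to the class of $f^{1/p^n}$ in $\Pb$, for $0\ne f\in S$ and $p^n>\ord(f)$.

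All extensions of $\ord$ to $S^+$ are conjugate under $\Aut(S^+/S)$. We may therefore extend $S\to\cO_{C^\flat}$ to an embedding $S^+\to\cO_{C^\flat}$ that induces the given valuation $v$.

\section{Fontaine rings and rational localizations}

We work with perfectoid algebras over the completion of the field $W(k)[p^{1/p^\infty}][1/p]$, and over its tilt. If $T$ is such an algebra, $T^\circ$ is its ring of power-bounded elements. A map is an \emph{almost isomorphism} if its kernel and cokernel are killed by all $p^{1/p^m}$, respectively by all $t^{1/p^m}$. We collect the results of \cite{Sch12} that we need.

\begin{theorem}[Scholze]\label{Scholze}
Let $T$ be a perfectoid algebra of characteristic zero.
\begin{enumerate}
\item Tilting is an equivalence of categories, and $T^\circ/p\cong T^{\flat\circ}/t$ functorially. If $B$ is integral perfectoid, then $B[1/p]$ is perfectoid with tilt $B^\flat[1/t]$, and $B\to B[1/p]^\circ$ is an almost isomorphism.
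\item For $\gamma\in T^\flat$, the rational localization $T\langle p^n/\gamma^\sharp\rangle$ is perfectoid with tilt $T':=T^\flat\langle t^n/\gamma\rangle$. If $\gamma\in T^{\flat\circ}$, the map
$$
T^{\flat\circ}[u^{1/p^\infty}]\big/\big((\gamma u)^{1/p^m}-t^{n/p^m}\mid m\ge0\big)\to T'^{\circ},\qquad u\mapsto t^n/\gamma,
$$
is an almost isomorphism modulo $t$.
\item For $f\in T^\circ$ and $c\ge0$, there is $\gamma\in T^{\flat\circ}$ such that $\max(|f|,|p|^c)=\max(|\gamma^\sharp|,|p|^c)$ at every point of $\Spa(T,T^\circ)$.
\item Finite \'etale $T$-algebras are perfectoid, and tilting identifies them with finite \'etale $T^\flat$-algebras.
\end{enumerate}
\end{theorem}

\begin{proof}
See \cite[Theorem 5.2, Lemma 5.6 and Proposition 5.17]{Sch12} for (1), \cite[Theorem 6.3 and Lemma 6.4]{Sch12} for (2), \cite[Corollary 6.7(i)]{Sch12} for (3), and \cite[Theorems 5.25 and 7.9]{Sch12} for (4).
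\end{proof}

Let $B$ be a perfect $P$-algebra. Then $B_\eta:=B^\wedge[1/t]$ is perfectoid, and $B/tB\to B_\eta^\circ/t$ is an almost isomorphism. Indeed, taking $p$-power roots shows that every $t^{1/p^m}$ kills the $t$-power torsion of $B^\wedge$ and multiplies $B_\eta^\circ$ into the image of $B^\wedge$. For $\gamma\in P$ and a power $n$ of $p$, we write
$$
U=U(\gamma,n):=\{|t|^n\le|\gamma|\},\qquad B_U:=B_\eta\langle t^n/\gamma\rangle .
$$
The next lemma is a version of \cite[Theorem 4.2]{B18}.

\begin{lemma}\label{Riemann}
The kernel and the cokernel of $B/tB\to B_U^\circ/t$ are killed by $(t\gamma)^{1/n}$.
\end{lemma}

\begin{proof}
For the moment, regard $t,\gamma,u$ as variables and consider
$$
\Lambda:=\mathbb{F}_p[t^{1/p^\infty},\gamma^{1/p^\infty}]\hookrightarrow\Lambda':=\mathbb{F}_p[\gamma^{1/p^\infty},u^{1/p^\infty}],\qquad t\mapsto(\gamma u)^{1/n}.
$$
The quotient $Q:=\Lambda'/\Lambda$ has as a basis the monomials $\gamma^au^b$ with $a<b$, so $t$ is injective on $Q$. The product of such a monomial with $\gamma^{1/n}$ lies in $\Lambda$ if $a+1/n\ge b$, and is divisible by $t$ otherwise. Hence $\gamma^{1/n}$ kills $Q/tQ$. Tensoring the exact sequence
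$$
0\to\Lambda/t\to\Lambda'/t\to Q/tQ\to0
$$
with $B$ over $\Lambda$, we see that $\gamma^{1/n}$ kills the kernel and the cokernel of $B/t\to(B\otimes_\Lambda\Lambda')/t$. The map from the last ring to $B_U^\circ/t$ is an almost isomorphism by Theorem \ref{Scholze}(2).
\end{proof}

\begin{definition}\label{gen}
Let $B$ be a perfect $P$-algebra.
\begin{enumerate}
\item $B$ \emph{splits covers} if, for every $U=U(\gamma,n)$, every finite \'etale $B_U$-algebra of constant rank is a product of copies of $B_U$.
\item $B$ is \emph{generically \'etale} if $B/tB$ is a filtered colimit of $\Pb$-algebras $B_\lambda$, each with the following property. There is a constant $c_\lambda$ such that, for every sufficiently large power $n$ of $p$, one can find
\begin{itemize}
\item $\gamma\in P$ with $v(\gamma)\le c_\lambda$,
\item a finite \'etale $P_U$-algebra $E$ of constant rank, where $U=U(\gamma,n)$,
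\item a $P_U$-algebra map $\iota:E\to B_U$ and a $\Pb$-algebra map $\alpha:B_\lambda\to E^\circ/t$,
\end{itemize}
such that $\iota\circ\alpha$ is the natural map $B_\lambda\to B_U^\circ/t$.
\end{enumerate}
\end{definition}

The element $\gamma$ in (2) may depend on $n$. Only its order, measured through $P\to\cO_{C^\flat}$, has to stay bounded.

\begin{lemma}\label{splits}
Both $(A^+)^\flat$ and $(S^+)^\wedge$ split covers.
\end{lemma}

\begin{proof}
Let $(B,\pi)$ be $(A^+,p)$ or $(S^+,t)$. We may assume that $U$ is nonempty. Approximate $\gamma^\sharp$, respectively $\gamma$, modulo $\pi^{n+1}$ by an element $g\in B$. This does not change the rational subset, and $g\ne0$. By Theorem \ref{Scholze}(2) and (4), it suffices to treat finite \'etale algebras over $B_1^\wedge[1/\pi]$, where $B_1:=B[\pi^n/g]$.

Let $B_1^h$ be the henselization of $B_1$ along $\pi$. By \cite[Proposition 5.4.53]{GR03}, the rings $B_1^h[1/\pi]$ and $B_1^\wedge[1/\pi]$ have the same finite \'etale algebras. So any such algebra is defined over $B_2[1/\pi]$ for some \'etale $B_1$-algebra $B_2$. The ring $B_2[1/\pi]$ is \'etale over the normal domain $B[1/\pi g]$, whose field of fractions is algebraically closed. It is therefore a finite product of normal domains with that same field of fractions. Over each factor, every finite \'etale algebra is split.
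\end{proof}

\begin{lemma}\label{generic}
Both $(A^+)^\flat$ and $(S^+)^\wedge$ are generically \'etale.
\end{lemma}

\begin{proof}
The ring $S^+/tS^+$ is the filtered colimit of the rings $B_\lambda=S'\otimes_{S^{1/q}}\Pb$, where $q$ is a power of $p$ and $S'\subset S^+$ is a module-finite extension of $S^{1/q}$ with separable extension of fraction fields. Choose $0\ne\gamma\in S^{1/q}$ such that $S'[1/\gamma]$ is \'etale over $S^{1/q}[1/\gamma]$. For each $n$, take $E:=S'\otimes_{S^{1/q}}P_U$ with the evident maps. The image of $S'$ lies in $E^\circ$ because it is integral over $P$.

The ring $A^+/pA^+$ is the filtered colimit of the rings $B_\lambda=R\otimes_{A_m}\Pb$, where $R\subset A^+$ is a module-finite extension of $A_m$. Choose $0\ne g\in A_m$ such that $R[1/g]$ is \'etale over $A_m[1/g]$, and put $T:=A_\infty^\wedge[1/p]$. Let $n>v(g)$. Theorem \ref{Scholze}(3) gives $\gamma_0\in T^{\flat\circ}$ with
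$$
\max(|g|,|p|^n)=\max(|\gamma_0^\sharp|,|p|^n)
$$
everywhere. Then $\gamma:=t\gamma_0$ lies in $P$, and $v(\gamma)=1+v(g)$ is independent of $n$. The subset $U=U(\gamma,n)$ is the tilt of $\{|p|^{n-1}\le|g|\}$, on which $g$ is invertible. So
$$
E^\sharp:=R\otimes_{A_m}T\langle p^{n-1}/g\rangle
$$
is finite \'etale of constant rank over $T\langle p^{n-1}/g\rangle$, and it maps to $(A^+)^\wedge[1/p]\langle p^{n-1}/g\rangle$. Let $\iota:E\to((A^+)^\flat)_U$ be the tilt of this map, and let $\alpha$ be the map $B_\lambda\to E^{\sharp\circ}/p\cong E^\circ/t$. The required compatibility is the functoriality in Theorem \ref{Scholze}(1).
\end{proof}

\section{Inverting sequences of small order}

A \emph{pointed} $\Pb$-algebra is a $\Pb$-algebra $B$ with a $\Pb$-algebra map
$$
\chi:B\to\cO_C/p=\cO_{C^\flat}/t .
$$
The valuation of $C$, truncated at $1$, gives a function $v:B\to[0,1]$ with $v(ab)=\min(1,v(a)+v(b))$. We define $\G(B)$ as in the introduction. It is a functor on pointed algebras. Since reduction modulo one element commutes with products and with localization,
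\begin{equation}\label{modp}
\G(A^+)/p=\G(A^+/p),\qquad\G(S^+)/t=\G(S^+/t).
\end{equation}

For $c=(c_j)/(s_j)\in\G(B)$, let $\overline v(c)$ be the class of the sequence $(v(c_j))$ modulo sequences that tend to zero. This is well defined by the formula for $v(ab)$, and it is preserved by maps of pointed algebras.

\begin{lemma}\label{criterion}
Let $f:B\to B'$ be a map of pointed $\Pb$-algebras. Assume the following for every $\varepsilon>0$.
\begin{enumerate}
\item For each $y\in B'$, there are $x,s\in B$ and $e\in B'$ with $v(s),v(e)<\varepsilon$ and $e\cdot(f(s)y-f(x))=0$.
\item If $x\in B$ and $e\in B'$ satisfy $ef(x)=0$, there is $s\in B$ with $sx=0$ and $v(s)<v(e)+\varepsilon$.
\end{enumerate}
Then $\G(f)$ is an isomorphism.
\end{lemma}

\begin{proof}
We apply the hypotheses to the $j$-th term of a sequence with $\varepsilon=2^{-j}$. By (2), a sequence in $B$ whose image is killed by an element of $\Sigma$ is itself killed by an element of $\Sigma$. So $\G(f)$ is injective. By (1), every sequence $y$ in $B'$ equals $f(x)/f(s)$ in $\G(B')$, for some sequence $x$ in $B$ and some $s\in\Sigma$. If $y\in\Sigma$, then $\overline v(x)=\overline v(y)=0$, so $x\in\Sigma$ and $1/y$ also lies in the image. So $\G(f)$ is surjective.
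\end{proof}

\begin{proposition}\label{absorb}
Let $B$ and $B'$ be perfect $P$-algebras equipped with $P$-algebra maps to $\cO_{C^\flat}$, and put $D:=B\otimes_PB'$. If $B$ is generically \'etale and $B'$ splits covers, then $\G(B'/t)\to\G(D/t)$ is an isomorphism.
\end{proposition}

\begin{proof}
The ring $D$ is perfect. Write $\chi$ for its map to $\cO_{C^\flat}$ and for the restrictions of that map. Note that $D/t$ is the filtered colimit of the rings $D_\lambda:=B_\lambda\otimes_{\Pb}B'/t$.

Fix $\lambda$ and $\varepsilon>0$. Take $n$ large, with $\gamma,U,E,\iota,\alpha$ as in Definition \ref{gen}, and put $w:=(t\gamma)^{1/n}$. Since $v(\gamma)\le c_\lambda$, we can arrange that
$$
v(\gamma)\le n\quad\text{and}\quad 2v(w)<\varepsilon .
$$
By the first inequality, $\chi$ extends compatibly to $P_U$, $B_U$, $B'_U$ and $D_U$.

The algebra $E\otimes_{P_U}B'_U$ is split. Hence every $P_U$-algebra map $E\to C^\flat$ factors through $\chi:B'_U\to C^\flat$. Choose a $P_U$-algebra map $\rho:E\to B'_U$ with $\chi\rho=\chi\iota$. Together with $\alpha$, it defines a $B'/t$-algebra map
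$$
\psi:D_\lambda\to (B'_U)^\circ/t
$$
which is compatible with $\chi$. Let $\delta\in D_U^\circ$ be the image of the idempotent of the diagonal under $\iota\otimes\rho:E\otimes_{P_U}E\to D_U$. Then $\chi(\delta)=1$ and $\delta\iota(a)=\delta\rho(a)$ for all $a\in E$. It follows that
\begin{equation}\label{diagonal}
\delta y=\delta\psi(y)\quad\text{in }D_U^\circ/t\qquad(y\in D_\lambda).
\end{equation}

We now check the hypotheses of Lemma \ref{criterion}. For (1), choose $\lambda$ so that $y$ comes from $D_\lambda$. By Lemma \ref{Riemann}, $w\psi(y)$ is the image of some $x\in B'/t$, and $w\delta$ is the image of some $e_0\in D/t$. By \eqref{diagonal}, the element $e_0(wy-x)$ vanishes in $D_U^\circ/t$. Another application of Lemma \ref{Riemann} gives
$$
we_0\,(wy-x)=0\quad\text{in }D/t .
$$
As $\chi(e_0)=\chi(w)$, we may take $s=w$ and $e=we_0$.

For (2), choose $\lambda$ so that $e$ lifts to $D_\lambda$ and the relation $ex=0$ holds there. Then $\psi(e)x=0$ in $(B'_U)^\circ/t$. By Lemma \ref{Riemann}, $w\psi(e)$ is the image of some $s_0\in B'/t$, and $ws_0x=0$. Finally, $v(ws_0)\le2v(w)+v(e)<v(e)+\varepsilon$.
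\end{proof}

\section{The untilt of the Hochster--Huneke algebra}

This section prepares for Main Theorem \ref{main3}. The ring $H$ is integral perfectoid with $H/pH=S^+/tS^+$. So $p,x_2,\ldots,x_d$ is a regular sequence on $H$ by Theorem \ref{HH}. Modulo $p^N$, every element of $H$ has the form
\begin{equation}\label{expansion}
\sum_{i<N}a_i^\sharp\,p^i\qquad(a_i\in S^+).
\end{equation}
The group $\Aut(S^+/S)$ acts on $H$ by $A$-algebra automorphisms.

Let $\Omega$ be a complete algebraically closed nonarchimedean field of mixed characteristic $p$. A \emph{point} of $H$ is a ring map $\chi:H\to\cO_\Omega$ with $|\chi(x_i)|<1$ for all $i$. By \eqref{untilt}, points correspond to ring maps $z:S^+\to\cO_{\Omega^\flat}$ with $z(t)^\sharp=p$ and $|z(t_i)|<1$, through the formula $\chi(a^\sharp)=z(a)^\sharp$. We call $z$ the tilt of $\chi$.

Fix the restriction of $z$ to $k[[t]]$. Then $z|_S$ is evaluation at the element $\tau=(z(t_2),\ldots,z(t_d))$ of the open unit polydisc $\Delta$ over $\Omega^\flat$, and $\chi|_A$ is evaluation at $\tau^\sharp$. We say that $\chi$ lies over $\tau$.

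We shall use the following standard fact \cite[Chapter V, \S2, no.~3]{Bou}. Let $B'$ be the integral closure of a normal domain $B$ in a normal algebraic extension of its field of fractions. Then two maps from $B'$ to a field that agree on $B$ differ by an element of $\Aut(B'/B)$.

\begin{lemma}\label{identity}
Let $f\in H$, $0\ne g\in A$ and $N>\ord(g)$. If $\chi(f)=0$ for all points with $|\chi(g)|>|p|^N$, then $\chi(f)=0$ for all points.
\end{lemma}

\begin{proof}
Fix a point, lying over $\tau\in\Delta$. The residue field of $\Omega$ is infinite, so we can choose $\tau_0\in\Delta$, with coordinates of absolute value $|p|$, such that $|g(\tau_0^\sharp)|=|p|^{\ord(g)}$. By continuity, $f$ vanishes at all points over a closed ball with center $\tau_0$ and radius $\varrho\in|\Omega^\times|$, $\varrho<1$. Choose $0<\kappa\le1$ with $|\tau-\tau_0|\le\varrho^\kappa$.

Let $c$ be a positive integer. Apply Theorem \ref{Scholze}(3) to $f$, multiply the resulting element by $t$, and approximate it $t$-adically. This gives $b\in S^+$ such that
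\begin{equation}\label{size}
\max(|\chi(pf)|,|p|^c)=\max(|z(b)|,|p|^c)
\end{equation}
at all points. Let $X^m+c_1X^{m-1}+\cdots+c_m\in S[X]$ be the minimal polynomial of $b$. Its roots are the conjugates of $b$. So the maximum of $|z(b)|$ on the points over any $\tau'\in\Delta$ is $\max_i|c_i(\tau')|^{1/i}$. Therefore $|c_i|\le|p|^{ci}$ on the ball.

Expand $c_i$ as a power series about $\tau_0$, with coefficients $a_J$. We have $|a_J|\le1$ and $|a_J|\varrho^{|J|}\le|p|^{ci}$. Hence
$$
|a_J|\varrho^{\kappa|J|}=|a_J|^{1-\kappa}\big(|a_J|\varrho^{|J|}\big)^\kappa\le|p|^{\kappa ci},
$$
and so $|c_i(\tau)|\le|p|^{\kappa ci}$. By \eqref{size}, $|\chi(pf)|\le|p|^{\kappa c}$ at the given point. Since $\kappa$ does not depend on $c$, we get $\chi(f)=0$.
\end{proof}

For the rest of this section, $R$ is a domain that is a module-finite extension of $A$, and $R\to H$ is an $A$-algebra map. For a point $\chi$ and $r\in R$, we write $\chi(r)$ for the value of $\chi$ on the image of $r$. A \emph{level} is the integral closure $S_1\subset S^+$ of $S$ in a finite Galois extension of its field of fractions. Every finite subset of $S^+$ lies in the perfect closure of some level.

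\begin{lemma}\label{level}
There is a level $S_1$ such that any two points $H\to\cO_\Omega$ whose tilts agree on $S_1$ agree on $R$.
\end{lemma}

\begin{proof}
Since $R$ is module-finite over $A$, it suffices to treat one element $r\in R$. Let $y\in H$ be its image, let $F\in A[X]$ be its minimal polynomial, and let $g\ne0$ be the discriminant of $F$. Take $N>\ord(g)$, and write $y$ modulo $p^N$ in the form \eqref{expansion}, with all $a_i$ in the perfect closure of a level $S_1$.

Let $\sigma\in\Aut(S^+/S_1)$. Then $y$ and $\sigma y$ are roots of $F$, and $\sigma y-y\in p^NH$. At a point $\chi$, two distinct roots of $\chi(F)$ are at distance at least $|\chi(g)|$. So $\chi(\sigma y-y)=0$ whenever $|\chi(g)|>|p|^N$. By Lemma \ref{identity}, this holds at every point. Two points whose tilts agree on $S_1$ differ by such a $\sigma$, and the lemma follows.
\end{proof}

\begin{lemma}\label{point}
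Let $\fp\subset R$ be a prime with $\dim R/\fp=1$ and $p\notin\fp$. Then there is a point $\chi:H\to\cO_\Omega$ whose kernel on $R$ is $\fp$, with $\Omega$ a completed algebraic closure of $W(k)[1/p]$.
\end{lemma}

\begin{proof}
A module over a domain is \emph{solid} if it has a nonzero linear map to that domain. By \cite[\S2]{Ho94}, a module over a complete local domain is solid if its top local cohomology is nonzero, and solidity is preserved by base change between Noetherian domains. Hence $H$ is solid over $R$, and there is a nonzero linear map $\lambda:H/\fp H\to R/\fp$.

A relation $p^n=p^{n+1}b$ in $H/\fp H$ would force the image of $p^n\lambda$ into $p^{n+m}(R/\fp)$ for all $m$, which is impossible. So $p$ is a nonzero divisor and a nonunit in the quotient of $H/\fp H$ by its $p$-power torsion. This quotient therefore maps to a valuation ring $V$ in which $p$ is a nonzero nonunit. Localizing $V$ at $\sqrt{pV}$ and dividing by the intersection of the powers of $(p)$, we may assume that $V$ has rank one. We obtain a map $\chi:H\to\cO_{\Omega'}$ for some $\Omega'$. Its kernel on $R$ is $\fp$, and it is a point because $\fp+pR$ contains a power of each $x_i$.

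The ring $\chi(A)$ is finite over $W(k)$. So $\chi(A_\infty)$ lies in the completed algebraic closure $\Omega\subset\Omega'$ of $W(k)[1/p]$. Since $\Omega^\flat$ is algebraically closed, the tilt of $\chi$ maps $S^+$ into $\Omega^\flat$. By \eqref{expansion}, $\chi(H)\subset\cO_\Omega$.
\end{proof}

\section{Main theorems}

\begin{proof}[Proof of Main Theorem \ref{main1}]
Put $D:=(A^+)^\flat\otimes_P(S^+)^\wedge$, with the maps to $\cO_{C^\flat}$ fixed in \S\ref{notation}. By Lemmas \ref{splits} and \ref{generic}, Proposition \ref{absorb} applies with the two factors in either order. We get isomorphisms of $\Pb$-algebras
\begin{equation}\label{iso}
\G(A^+/p)\xrightarrow{\ \cong\ }\G(D/t)\xleftarrow{\ \cong\ }\G(S^+/t),
\end{equation}
and both preserve $\overline v$. In view of \eqref{modp}, this proves the first assertion.

The ring $\G(A^+)$ is $p$-torsion free. Its reduction modulo $p$ is nonzero, because no element of $\Sigma$ is divisible by $p$. The Frobenius map $A^+/p^{1/p}\to A^+/p$ is bijective, and it stays bijective after taking products and inverting $\Sigma$. So $\G(A^+)^\wedge$ is integral perfectoid. Since $\G(S^+)$ is perfect,
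$$
(\G(A^+)^\wedge)^\flat\cong\varprojlim_{b\mapsto b^p}\G(S^+)/t\cong\varprojlim_n\G(S^+)/t^{p^n}=\G(S^+)^\wedge
$$
as $P$-algebras. The last assertion now follows from \eqref{untilt}.
\end{proof}

The existence statement in the following corollary is due to Andr\'e \cite{An2} and Shimomoto \cite{Sh18}. The description of the algebra is new.

\begin{corollary}\label{existence}
Let $R$ be a complete Noetherian local domain of mixed characteristic, with dimension $d$ and residue field $k$. Then $R^+$ maps to $W(\G(S^+)^\wedge)/(p-[t])$, and this makes the latter an integral perfectoid big Cohen-Macaulay $R$-algebra.
\end{corollary}

\begin{proof}
Choose a module-finite extension $A\subset R$. Main Theorem \ref{main1} gives the map. The target is $p$-torsion free, and its reduction modulo $p$ is $\G(S^+/t)$. By Theorem \ref{HH}, each $t_{i+1}$ is a nonzero divisor on $S^+/(t_1,\ldots,t_i)$. This property passes to products and localizations. Finally, $\G(S^+)/(t_1,\ldots,t_d)\ne0$, because every element of $(t_1,\ldots,t_d)S^+$ has order at least $1$.
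\end{proof}

Main Theorem \ref{main1} also shows that $p$ can be interchanged with another parameter.

\begin{corollary}
If $d\ge2$, then $\G(A^+)/(p,x_2)$ has a ring automorphism that interchanges $p^{1/p^n}$ and $x_2^{1/p^n}$ for every $n$.
\end{corollary}

\begin{proof}
The automorphism of $S$ interchanging $t_1$ and $t_2$ preserves $\ord$. So it extends to an automorphism of $S^+$ that preserves $v$. This extension acts on $\G(S^+)/(t_1,t_2)\cong\G(A^+)/(p,x_2)$.
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{main2}]
Let $B$ be a pointed $\Pb$-algebra. Take sequences $u=(u_j)$ and $f_1=(f_{1j}),\ldots,f_l=(f_{lj})$ in $B$, and put $\theta_j:=\theta_B(u_j;(f_{1j},\ldots,f_{lj}))$. Order the classes of bounded real sequences modulo null sequences by declaring $(a_j)\le(b_j)$ if $\limsup(a_j-b_j)\le0$. We claim that the class of $(\theta_j)$ is the least element of
\begin{equation}\label{least}
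\{\overline v(c)\mid c\in\G(B),\ cu\in(f_1,\ldots,f_l)\G(B)\}.
\end{equation}
Choosing $c_j$ in the $j$-th colon ideal with $v(c_j)<\theta_j+2^{-j}$ shows that this class belongs to the set. Conversely, let $c=(c_j)/(s_j)$ be as in \eqref{least}. There is $(e_j)\in\Sigma$ such that $e_jc_j$ lies in the $j$-th colon ideal for all $j$. Then $\theta_j\le v(e_j)+v(c_j)$, which proves the claim. Note that \eqref{least} does not change when $u$ and the $f_i$ are multiplied by units of $\G(B)$.

Now let $B$ be one of $A^+/p$ and $S^+/t$, let $B'$ be the other, and take $y\in B^r$. Under \eqref{iso}, the constant sequence $y$ corresponds to $(y_j)/(s_j)$ with $y_j\in B'^r$ and $(s_j)\in\Sigma$. By homogeneity, the values of our polynomials at $(y_j)/(s_j)$ and at $(y_j)$ differ by units. As \eqref{iso} preserves $\overline v$, the claim gives
$$
\lim_{j\to\infty}\theta_{B'}(u_a(y_j);I_a(y_j))=\theta_B(u_a(y);I_a(y))\qquad(1\le a\le m).
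$$
So each of the two sets lies in the closure of the other.
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{main3}]
Assume first that $A\to R$ is \'etale after inverting $px_2\cdots x_d$. By Abhyankar's lemma and purity of the branch locus, there is an $m$ such that the normalization $R'$ of the compositum of $R$ and $A':=A[x_2^{1/m},\ldots,x_d^{1/m}]$ is \'etale over $A'$ after inverting $p$. Map $A'$ to $H$ by $x_i^{1/m}\mapsto(t_i^{1/m})^\sharp$. By Lemma \ref{splits} with $\gamma=1$ and Theorem \ref{Scholze}(4), the algebra $R'\otimes_{A'}H[1/p]$ is split. This gives a map $R\to H[1/p]$, whose image lies in $H[1/p]^\circ$ by integrality.

It remains to see that $H[1/p]^\circ=H$. If $y\in H[1/p]^\circ$, then $py\in H$, and its class in $H/pH=S^+/tS^+$ is killed by all $t^{1/p^n}$. But if $a\in S^+$ and $t^{1/p^n}a\in tS^+$ for all $n$, then $a/t$ has no pole on the normalization of $S[a]$, so $a\in tS^+$. Hence $y\in H$.

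Conversely, assume that there is an $A$-algebra map $R\to H$, and that $A\to R$ is not \'etale after inverting $px_2\cdots x_d$. We derive a contradiction in four steps.

\smallskip
\emph{Step 1: a ramified point.} By purity, $A\to R$ ramifies at a height one prime $Q$ not containing $px_2\cdots x_d$. Write $Q\cap A=hA$. The residue characteristic at $Q$ is zero, so there are a prime number $\ell$ and a relation
\begin{equation}\label{ramified}
bh=ar^\ell\qquad\text{with }r\in R\text{ and }a,b\in R\setminus Q.
\end{equation}
Some derivative $\partial h/\partial x_j$ with $j\ge2$ lies outside $hA$. Otherwise all higher derivatives of $h$ would lie in $hA$, and the Taylor series of $h$ at one of its zeros in characteristic zero would vanish. Choose a prime $\fp\supset Q$ with $\dim R/\fp=1$ that does not contain $px_2\cdots x_d\cdot ab\cdot\partial h/\partial x_j$.

Let $\chi_0:H\to\cO_\Omega$ be the point given by Lemma \ref{point}. Let $z_0$ be its tilt, lying over $\tau_0$, and put $\xi:=\tau_0^\sharp$. Then $h(\xi)=0$, while $(\partial h/\partial x_j)(\xi)$ and all coordinates $\xi_i$ are nonzero. Choose $N$ with
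$$
|p|^N<|p|^2\min(|\chi_0(a)|,|\chi_0(b)|).
$$
Let $S_1$ be a level as in Lemma \ref{level}. Enlarge it so that the images of $a$ and $b$ have expansions \eqref{expansion} modulo $p^N$ with coefficients in its perfect closure. Then a point $\chi$, with values in $\Omega$ or in an extension of $\Omega$, satisfies
\begin{equation}\label{close}
\chi(a)\equiv\chi_0(a),\qquad\chi(b)\equiv\chi_0(b)\pmod{p^N}
\end{equation}
as soon as its tilt is close enough to $z_0$ on a certain finite subset of $S_1$. Choose $s\in S_1$ that generates the extension of fraction fields. Let $\Phi\in S[X]$ be its minimal polynomial and let $\delta\ne0$ be the discriminant of $\Phi$. Then $S_1[1/\delta]=S[1/\delta][X]/(\Phi)$.

\smallskip
\emph{Step 2: moving off the branch locus of $S_1$.} Let $\epsilon=(1,\zeta_p,\zeta_{p^2},\ldots)\in\cO_{\Omega^\flat}$ be given by primitive roots of unity. Multiplying the coordinates of $\tau_0$ by elements of $\epsilon^{p^m\mathbb{Z}}$ does not change $\tau_0^\sharp$. For each $m$, the resulting points form a product of infinite subsets of closed discs, whose radii tend to zero as $m\to\infty$. The nonzero power series $\delta$ cannot vanish on such a product. So there is a sequence $\tau_m\to\tau_0$ with $\tau_m^\sharp=\xi$ and $\delta(\tau_m)\ne0$.

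Extend evaluation at $\tau_m$ to a map $z_m:S_1\to\cO_{\Omega^\flat}$. The values of $z_m$ on generators of $S_1$ are roots of convergent sequences of monic polynomials. Hence a subsequence of $(z_m)$ converges pointwise to a map $S_1\to\cO_{\Omega^\flat}$ over $\tau_0$. After composing with an element of $\Aut(S_1/S)$, we may assume that the limit is $z_0|_{S_1}$. We have thus found $z_*:S_1\to\cO_{\Omega^\flat}$, as close to $z_0$ as we wish, lying over some $\tau_*$ with $\tau_*^\sharp=\xi$ and $\delta(\tau_*)\ne0$.

\smallskip
\emph{Step 3: a point near the branch divisor of $R$.} The value group of $\Omega$ is $|p|^{\mathbb{Q}}$. Take a small real number $\varrho>0$ outside this group. Let $L$ be the completion of $\Omega(T)$ for the Gauss norm with $|T|=\varrho$. Then $|L^\times|/|\Omega^\times|$ is infinite cyclic, generated by $\varrho$. Let $\Omega'$ be the completion of an algebraic closure $\overline L$, and put $w:=1+T/\xi_j$.

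For any given $m$, if $\varrho$ is small enough, the binomial series gives a $p^m$-th root of $w$ that is congruent to $1$ modulo $p$. So we can choose $u=(w,w^{1/p},\ldots)\in\Omega'^\flat$ in such a way that $|u-1|\to0$ as $\varrho\to0$. Put $L_n:=L(w^{1/p^n})$.

Let $\tau'$ be obtained from $\tau_*$ by multiplying its $j$-th coordinate by $u$. Then $\xi':=\tau'^\sharp$ is obtained from $\xi$ by adding $T$ to its $j$-th coordinate. Let $\Lambda$ be the closure of $\Omega^\flat(u)$ in $\Omega'^\flat$. Since $z_*(s)$ is a simple root of $\Phi$ evaluated at $\tau_*$, Hensel's lemma gives, for small $\varrho$, a map $z':S_1\to\cO_\Lambda$ over $\tau'$ that is close to $z_*$. Extend $z'$ to $S^+\to\cO_{\Omega'^\flat}$, and let $\chi'$ be the corresponding point of $H$. With our choices, $\chi'$ satisfies \eqref{close}.

Every $\sigma\in\operatorname{Gal}(\overline L/\bigcup_nL_n)$ acts on $\Omega'$, and its tilt fixes $\Lambda$ pointwise. So the tilts of $\chi'$ and $\sigma\chi'$ agree on $S_1$. By Lemma \ref{level}, $\sigma$ fixes $\chi'(R)$ pointwise. As $\chi'(R)$ is finite over $\chi'(A)\subset L$, we conclude that $\chi'(R)\subset L_n$ for some $n\ge1$.

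\smallskip
\emph{Step 4: the contradiction.} By \eqref{close}, the quotient of $\chi'(a)/\chi'(b)$ by $\chi_0(a)/\chi_0(b)\in\Omega^\times$ is at distance less than $|p|^2$ from $1$. Hence $\chi'(a)/\chi'(b)$ is an $\ell$-th power in the complete field $L_n$. By \eqref{ramified}, so is $h(\xi')$.

On the other hand, for small $\varrho$ we have
$$
|h(\xi')|=|(\partial h/\partial x_j)(\xi)|\cdot\varrho ,
$$
which generates $|L^\times|/|\Omega^\times|\cong\mathbb{Z}$. So an $\ell$-th root of $h(\xi')$ has degree $\ell$ over $L$. Since $[L_n:L]$ is a power of $p$, we must have $\ell=p$. By Kummer theory,
$$
h(\xi')^{p^{n-1}}\in w^{\mathbb{Z}}\cdot(L^\times)^{p^n}.
$$
Taking absolute values and using $|w|=1$, we get $p^{n-1}\in p^n\mathbb{Z}$, which is absurd. This proves the equivalence.

\smallskip
Finally, a $\Pb$-algebra map $A^+/p\to S^+/t$ would induce a $P$-algebra map $(A^+)^\flat\to(S^+)^\wedge$, and hence an $A$-algebra map $A^+\to H$ by \eqref{untilt}. For $d\ge2$ this is impossible, because $A[\sqrt{x_2+p}\,]$ is ramified along $x_2+p$.
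\end{proof}

\begin{remark}
The first part of the proof shows that, if $R$ maps to $H$ over $A$, then $R[1/p]$ has a regular module-finite extension. Using the trace, $R[1/p]$ is then Cohen-Macaulay. So a normal domain $R$ for which $R[1/p]$ is not Cohen-Macaulay has no such map, whichever parameters $x_2,\ldots,x_d$ are chosen. By Corollary \ref{existence}, it still maps to the untilt of $\G(S^+)^\wedge$.
\end{remark}

\section{Comments and open problems}

Main Theorem \ref{main2} transfers statements modulo $p$ and up to elements of arbitrarily small order. For example, Theorem \ref{HH} gives
$$
\theta_B\big(y;(t_2,\ldots,t_i)\big)=\theta_B\big(t_{i+1}y;(t_2,\ldots,t_i)\big)\qquad(y\in B,\ 1\le i<d)
$$
for $B=S^+/t$, and hence for $B=A^+/p$. This is a valuative form of colon-capturing in mixed characteristic, for which see Heitmann and Ma \cite{HM17}. Our method does not give Bhatt's stronger theorem \cite{B20}, that $A^+/p$ is itself Cohen-Macaulay.

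\begin{problem}
Can Bhatt's theorem be deduced from Theorem \ref{HH} by tilting?
\end{problem}

The functor $\G$ consists of two operations: passing to sequences and inverting $\Sigma$. Main Theorem \ref{main3} shows that they cannot both be dropped. It does not decide whether the first alone is enough.

\begin{problem}
Which module-finite extensions $R$ of $A$ admit $A$-algebra maps $R\to H/p^NH$ for every $N$?
\end{problem}

The proof of Main Theorem \ref{main3} uses that $\Aut(S^+/S)$ fixes the image of $A$ in $H$. It says nothing about other ways of mapping $A$ to $H$.

\begin{problem}
Is there a complete local domain of mixed characteristic, with dimension $d$ and residue field $k$, over which $H$ has no structure of a big Cohen-Macaulay algebra at all?
\end{problem}

\end{document}
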